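\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
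\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The Kobayashi--Hitchin correspondence for fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Dervan and Sektnan that a polarised fibration admits an optimal symplectic connection if and only if it is polystable. We first split the equation into the Hermite--Einstein equation on a bundle of semisimple Lie algebras and a linear equation, without assuming isotriviality. We then bound the stability invariant of a degeneration from below in terms of a filtration of this bundle, and characterise equality. Finally, we compute the infimum of the $L^2$-norm of the optimal symplectic connection operator algebraically, and show that an unstable fibration has an optimal destabilising degeneration.
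\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Donaldson and Uhlenbeck--Yau \cite{Don85,UY86}, the holomorphic vector bundles that carry Hermite--Einstein metrics are exactly the slope polystable ones. The Yau--Tian--Donaldson programme seeks a statement of the same shape for polarised manifolds, with constant scalar curvature K\"ahler (cscK) metrics on one side and a form of K-stability on the other.

Dervan and Sektnan \cite{DSa,DSb} have proposed a correspondence lying between these two. Throughout, a \emph{fibration} $\pi:(X,H)\to(B,L)$ is a smooth morphism of smooth complex projective varieties with connected fibres, where $L$ is ample, $H$ is relatively ample, every fibre $(X_b,H_b)$ admits a cscK metric, and $\dim\Aut(X_b,H_b)$ is independent of $b$. These are the hypotheses under which they define an \emph{optimal symplectic connection}: a fibrewise cscK form in $c_1(H)$ solving an equation $p(\theta)=0$, recalled in Section \ref{sec:background}. They also attach two numbers $W_0,W_1$ to each degeneration of the fibration, and conjecture that the resulting notion of polystability is equivalent to the existence of a solution \cite[Conjecture 1.3]{DSb}. We use Hallam's form of the definition \cite{Hal}, which disregards subsets of codimension two in $B$, as an example of Hattori shows one must.

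Several parts of the conjecture are known. Existence implies semistability \cite{DSb}. Hallam \cite[Theorem 1.4]{Hal} proved that it implies polystability with respect to \emph{product-type} degenerations, those which are products locally over $B$. In the other direction, Ortu \cite{Ort} proved existence on stable small deformations of a fibration that already has a solution. For isotrivial fibrations with trivial $\Aut_0(\pi)$, McCarthy \cite{McC} showed that existence is equivalent to polystability of a principal bundle, leaving open the comparison with stability of the fibration. We prove the whole conjecture.

\begin{theorem}\label{thm:main}
A fibration admits an optimal symplectic connection if and only if it is polystable.
\end{theorem}

The Lie algebras of the groups $\Aut(X_b,H_b)$ form a vector bundle $\g=\z\oplus\s$ over $B$, where $\z$ is the centre and $\s$ is semisimple. Our starting point is that the symplectic parallel transport of a fibrewise cscK form preserves this bundle, even though it changes the complex structure of the fibres. The equation then decouples. Its central part is linear, and is obstructed by a Futaki invariant $\Fut$ on the space $\ft$ of real holomorphic sections of $\z$.

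\begin{theorem}\label{thm:criterion}
A fibration admits an optimal symplectic connection if and only if the vector bundle $\s$ is slope polystable and $\Fut$ vanishes on $\ft$.
\end{theorem}

This extends McCarthy's theorem, and a related simplification of the equation for Fano fibrations in \cite{DSc}. It also shows that existence does not depend on the choice of K\"ahler metric in $c_1(L)$, as was expected in \cite{DSa}.

Next we turn to degenerations. A normal degeneration with $W_0=0$ determines an element $\zeta\in\ft$ and a filtration $F$ of $\s$, which has a weighted degree $\deg_QF$. Write $n$ and $m$ for the dimensions of the base and the fibres.

\begin{theorem}\label{thm:formula}
Every normal fibration degeneration with $W_0=0$ satisfies
\[
W_1\geq\binom{m+n}{n-1}\bigl(\Fut(\zeta)-2(m+1)\deg_QF\bigr).
\]
Equality holds if and only if the degeneration is product-type away from a closed subset of codimension at least two in $B$.
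\end{theorem}

The main difficulty is the strict inequality for degenerations with bad fibres over a divisor. It rests on a local estimate for modifications of a family of cscK manifolds over a point of a surface. A consequence is that product-type degenerations suffice to test polystability over a curve, as Hallam anticipated.

Dervan and Sektnan also bound the $L^1$-norm of $p(\theta)$ from below by degenerations \cite[Theorem 1.2]{DSb}. For the $L^2$-norm we obtain an equality, in the manner of Atiyah--Bott \cite{AB83} and Donaldson \cite{Don05}.

\begin{theorem}\label{thm:AB}
We have
\[
\inf_\omega\|p(\theta_\omega)\|_{L^2}=\max\Bigl\{0,\ \binom{m+n}{n}^{-1}\sup_{\X}\frac{-W_1(\X)}{\|\X\|}\Bigr\},
\]
where $\omega$ runs over the fibrewise cscK forms in $c_1(H)$, and $\X$ over the normal fibration degenerations with $W_0=0$ and nonzero $L^2$-norm $\|\X\|$. The infimum is zero if and only if the fibration is semistable. If it is positive, the supremum is attained.
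\end{theorem}

Several ideas are borrowed. The use of the adjoint bundle follows the theory of principal bundles \cite{RS88,AB01}, and degenerations built from parabolic reductions appear in an example of McCarthy in \cite{Hal}. Computing $W_1$ on hyperplane sections of the base is due to Hattori \cite{Hat1}. Our local estimate is a two-parameter analogue of his minimisation theorem for CM degrees \cite{Hat2}. Like that theorem, it builds on Sz\'ekelyhidi's application \cite{Sze15} of Donaldson's bound on Chow weights \cite{Don05} to filtrations. We stay in the polarised setting of the conjecture, and do not treat transcendental classes or the strictly K-semistable fibres allowed in \cite{Ort}.

\subsection*{Outline}
Section \ref{sec:background} fixes conventions. In Section \ref{sec:potentials} we study the bundle $\g$ and prove Theorem \ref{thm:criterion}. Section \ref{sec:filtrations} relates degenerations to filtrations of $\s$. Section \ref{sec:local} contains the local estimate and the proof of Theorem \ref{thm:formula}. We prove Theorem \ref{thm:main} in Section \ref{sec:polystability} and Theorem \ref{thm:AB} in Section \ref{sec:AB}.

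\section{Background}\label{sec:background}

\subsection{K\"ahler geometry}
Put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$. Let $(Y,H)$ be a polarised manifold of dimension $d$, and let $h=e^{-\phi}$ be a metric on $H$ with K\"ahler curvature $\omega=dd^c\phi$. We write $\Delta f=\phi^{\alpha\bar\beta}f_{\alpha\bar\beta}$. The scalar curvature $S(\omega)$ is the trace of $\Ric(\omega)=-dd^c\log\det(\phi_{\alpha\bar\beta})$, and $\hat S$ is its average.

The automorphisms of the line bundle $H$, covering automorphisms of $Y$, form a linear algebraic group. An element of its Lie algebra $\hg(Y)$ is a holomorphic operator on sections, locally of the form $D=\xi^\alpha\partial_\alpha+f$. Its \emph{potential} is the global function $u_D=f+\xi(\phi)$, and $\xi^\alpha=\phi^{\alpha\bar\beta}\partial_{\bar\beta}u_D$. The map $D\mapsto u_D$ identifies $\hg(Y)$ with the complex holomorphy potentials, and the commutator with the bracket
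\[
\{u,w\}=\phi^{\alpha\bar\beta}(u_{\bar\beta}w_\alpha-u_\alpha w_{\bar\beta}).
\]
If $\omega$ is cscK, the Matsushima--Lichnerowicz theorem says that this space is closed under complex conjugation. The group is then reductive, and the imaginary potentials form the Lie algebra of a maximal compact subgroup.

We call $D$ \emph{rational} if a positive integer multiple of it generates a $\C^*$-action. For very ample $H$, this means that $D$ is diagonalisable on $H^0(Y,H)$ with rational eigenvalues. By the equivariant Riemann--Roch theorem, the following traces on $H^0(Y,kH)$ are polynomials in $k$ once higher cohomology vanishes, with
\begin{align}
d!\tr D&=k^{d+1}\!\int_Y u_D\,\omega^d+\frac{k^d}{2}\int_Y u_DS(\omega)\,\omega^d+O(k^{d-1}),\label{eq:tr1}\\
d!\tr DD'&=k^{d+2}\!\int_Y u_Du_{D'}\,\omega^d+k^{d+1}\!\int_Y u_D\Bigl(\frac{\hat S}{2}u_{D'}-\Delta u_{D'}\Bigr)\omega^d+O(k^d).\label{eq:tr2}
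\end{align}
We use \eqref{eq:tr1} when $D$ is rational or $\omega$ is cscK, and \eqref{eq:tr2} when $\omega$ is cscK. For real $u_D$ and $D'=D$, the formulae are the linear and quadratic parts of $\int_Y e^{k(\omega+u_D)}\bigl(1+\frac12(\Ric(\omega)-\Delta u_D)+\cdots\bigr)$. The other cases follow by linearity, polarisation, and the independence of the integrals in \eqref{eq:tr1} from the metric.

\subsection{K-stability}
A test configuration $(\Y,\H)$ for $(Y,H)$ corresponds to a decreasing $\Z$-filtration $G$ of the section ring, through the Rees algebra $\bigoplus_{k,a}t^{-a}G^aH^0(Y,kH)$. Put $N_k=h^0(Y,kH)$, and let $w_k=\sum_aa\dim\gr^aH^0(Y,kH)$ be the total weight. We normalise the Donaldson--Futaki invariant by
\[
\frac{w_k}{kN_k}=\mathrm{const}-\frac{\DF(\Y,\H)}{2(H^d)}\,k^{-1}+O(k^{-2}).
\]
Normalising $\Y$ does not increase $\DF$ \cite{RT07}. If $\Y$ is normal, with canonical compactification $\overline\Y\to\P^1$, then \cite[Proposition 3.12]{BHJ17}
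\begin{equation}\label{eq:DFint}
\DF(\Y,\H)=\frac{\hat S}{d+1}\overline\H^{\,d+1}+K_{\overline\Y/\P^1}\cdot\overline\H^{\,d}.
\end{equation}
If the central fibre is smooth and $D\in\hg(\Y_0)$ acts on $\gr^a$ by $a$, then \eqref{eq:tr1} gives
\begin{equation}\label{eq:DFFut}
\DF(\Y,\H)=\int_{\Y_0}u_D(\hat S-S(\omega))\,\omega^d.
\end{equation}
Finally, if $(Y,H)$ is cscK then $\DF\geq0$, and a normal test configuration with $\DF=0$ is a product \cite{BDL}.

\subsection{Differential geometry of fibrations}
Let $\pi:(X,H)\to(B,L)$ be a fibration with $n\geq1$. From now on $\hat S$, $\Delta$ and $\{\,,\}$ refer to the fibres, and $V=H_b^m$. Fix a K\"ahler metric $\omega_B=\frac{\sqrt{-1}}{2\pi}g_{i\bar l}\,ds^i\wedge d\bar s^l$ in $c_1(L)$. A \emph{relatively cscK metric} is a form $\omega=dd^c\phi\in c_1(H)$ that is cscK on every fibre; such forms exist by \cite[Lemma 3.8]{DSa}. Using Latin indices on the base and Greek indices on the fibres, set
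\[
v_i=\partial_i-\phi^{\alpha\bar\beta}\phi_{i\bar\beta}\,\partial_\alpha,\qquad
c_{i\bar l}=\phi_{i\bar l}-\phi^{\alpha\bar\beta}\phi_{i\bar\beta}\phi_{\alpha\bar l},\qquad
A_i=\db v_i|_{X_b}.
\]
These are the horizontal lifts, the horizontal part of $\omega$, and the Kodaira--Spencer forms. Put $c=g^{i\bar l}c_{i\bar l}$ and $|A|^2=g^{i\bar l}\langle A_i,A_l\rangle$. Since $\omega$ is closed, horizontal transport is a symplectomorphism between fibres.

Let $\rho=-dd^c\log\det(\phi_{\alpha\bar\beta})$, and let $\Lambda\rho$ be the $\omega_B$-trace of its horizontal part. We need two standard identities (see \cite{Sch12}):
\begin{equation}\label{eq:Sch}
[v_i,\bar v_l]=\{c_{i\bar l},\,\cdot\,\},\qquad \Lambda\rho=-\Delta c-|A|^2.
\end{equation}
Both can be read off at a point where $\phi_{\alpha\bar\beta}=\delta_{\alpha\beta}$ and $\phi_{i\bar\beta}=\phi_{\alpha\bar\beta\gamma}=0$. The volume form of $\omega+j\omega_B$ is a constant multiple of $(1+j^{-1}c+O(j^{-2}))\,\omega^m\wedge\omega_B^n$, and so
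\begin{equation}\label{eq:expansion}
S(\omega+j\omega_B)=\hat S+j^{-1}\bigl(S(\omega_B)+\theta\bigr)+O(j^{-2}),
\end{equation}
where
\begin{equation}\label{eq:theta}
\theta=\Lambda\rho-\Delta c=-2\Delta c-|A|^2.
\end{equation}
This is the function written $\Delta_{\mathcal V}\Lambda_{\omega_B}\mu^*F_{\H}+\Lambda_{\omega_B}\rho_{\H}$ in \cite{DSa,DSb}; the expansion \eqref{eq:expansion} fixes all sign conventions.

Let $E_b$ be the space of real holomorphy potentials on $X_b$ with mean zero. Let $p$ be the fibrewise $L^2$-projection onto $E_b$, extended complex linearly.

\begin{definition}[\cite{DSa}]
A relatively cscK metric is an \emph{optimal symplectic connection} if $p(\theta)=0$.
\end{definition}

\subsection{Stability of fibrations}
A \emph{fibration degeneration} is a variety $\X$ with a $\C^*$-equivariant projective morphism $\Pi:\X\to B\times\C$ that has connected fibres and is flat over $\C$, together with an equivariant $\Pi$-ample line bundle $\H$ and an isomorphism $(\X_1,\H_1)\cong(X,rH)$ over $B$. We divide $\H$ by $r$, so that $r=1$ and $\H$ is a $\Q$-line bundle. All our statements are unchanged if $H$ and $\H$ are replaced by a common multiple, and we do this freely. In particular we assume that the sheaves $R_k=\pi_*(kH)$ are vector bundles, that the fibres have no higher cohomology for $k\geq1$, and that $R=\bigoplus_kR_k$ is generated by $R_1$.

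A degeneration is a \emph{product} if it is $X\times\C$ with the action given by a one-parameter group of automorphisms of $(X,H)$ over $B$. It is \emph{product-type} if this holds locally over $B$. An open subset of $B$ is \emph{big} if its complement has codimension at least two. The numbers $W_0,W_1$ are defined by
\[
\DF(\X,jL+\H)=j^nW_0+j^{n-1}W_1+O(j^{n-2}).
\]

\begin{definition}[\cite{DSb,Hal}]
The fibration is \emph{semistable} if every degeneration has $W_0\geq0$, and $W_1\geq0$ when $W_0=0$. It is \emph{polystable} if, in addition, every degeneration with $W_0=W_1=0$ normalises to a product over a big open subset of $B$.
\end{definition}

For normal $\X$, formula \eqref{eq:DFint} shows that $W_0$ is a positive multiple of $\DF(\X_b,\H_b)$ for general $b$. So $W_0\geq0$, with equality exactly when the general $\X_b$ is a product. Since normalisation does not increase $\DF$, \emph{both conditions need only be tested on normal degenerations with $W_0=0$}.

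It is convenient to put $W=\binom{m+n}{n-1}^{-1}W_1$. The average scalar curvature of $(X,jL+H)$ is
\[
\hat S-j^{-1}\frac{n}{V(L^n)}\,L^{n-1}\cdot\Bigl(\frac{\hat S}{m+1}H^{m+1}+K_X\cdot H^m\Bigr)+O(j^{-2}).
\]
Inserting this in \eqref{eq:DFint}, the terms in $K_B$ cancel. For normal $\X$ and general $b$ we get
\begin{equation}\label{eq:W}
\begin{split}
W(\X)={}&L^{n-1}\cdot\Bigl(\frac{\hat S}{m+2}\overline\H^{\,m+2}+K_{\overline\X/B\times\P^1}\cdot\overline\H^{\,m+1}\Bigr)\\
&-\frac{\overline\H_b^{\,m+1}}{V}\,L^{n-1}\cdot\Bigl(\frac{\hat S}{m+1}H^{m+1}+K_{X/B}\cdot H^m\Bigr).
\end{split}
\end{equation}
Let $C$ be the intersection of $n-1$ general members of a very ample system $|NL|$. By Bertini's theorem $\X|_C$ is a normal degeneration of $X|_C$, and adjunction gives
\begin{equation}\label{eq:restrict}
W(\X|_C)=N^{n-1}W(\X).
\end{equation}

\section{The bundle of holomorphy potentials}\label{sec:potentials}

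\subsection{The connection}
The spaces $\hg(X_b)$ are the spaces of sections, on the fibres, of the relative Atiyah bundle of $H$. Their dimension is constant, so by Grauert's theorem they form an algebraic vector bundle of Lie algebras $\hg$ on $B$, which acts on $R$ by derivations. Given a relatively cscK metric, we identify smooth sections of $\hg$ with their potentials. Let $K_b$ be the compact group of isometries of $X_b$ generated by the Hamiltonian flows of $E_b$.

\begin{proposition}\label{prop:connection}
Let $\omega$ be a relatively cscK metric.
\begin{enumerate}[label=(\roman*)]
\item The operators $\nabla_i=v_i$ and $\nabla_{\bar l}=\bar v_l$ preserve the smooth sections of $\hg$. They define the Chern connection of the $L^2$-metric, and this connection preserves the bracket, complex conjugation and the mean value.
\item The curvature $\Theta_{i\bar l}=[\nabla_i,\nabla_{\bar l}]$ equals $\ad p(c_{i\bar l})$.
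\item The functions $c-p(c)$ and $|A|^2$ are $K_b$-invariant on each fibre.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $D=\xi^\alpha\partial_\alpha+f$ is a local holomorphic section of $\hg$, then
\[
\partial_{\bar l}u_D=\xi^\alpha\phi_{\alpha\bar l}=\phi^{\alpha\bar\beta}\phi_{\alpha\bar l}\,\partial_{\bar\beta}u_D.
\]
That is, $\bar v_lu_D=0$. By the Leibniz rule, $\bar v_l$ preserves the smooth sections of $\hg$ and acts on them as the $\db$-operator. The fibres are cscK, so the space of smooth sections is closed under conjugation. Hence it is also preserved by $v_i$. Horizontal transport is symplectic, so it preserves brackets and integrals.

(ii) By (i) and \eqref{eq:Sch}, the operator $\{c_{i\bar l},\cdot\}$ preserves $\hg_b$. Put $c'=c_{i\bar l}-p(c_{i\bar l})$. For $u\in E_b$ the function $\{u,c'\}$ has mean zero and is a holomorphy potential, so it lies in $E_b\otimes\C$. It is also orthogonal to $E_b\otimes\C$, because $c'$ is and $K_b$ acts unitarily. So $\{u,c'\}=0$. This proves (ii) and the first part of (iii).

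(iii) Use horizontal transport along a path from $b$ to identify the fibres with one symplectic manifold, carrying complex structures $J_\tau$. By (i), the spaces of real holomorphy potentials are all identified with $E_b$. Thus $K_b$ preserves every $J_\tau$, and therefore $\dot J_0$. If the path has velocity $\partial_i+\partial_{\bar i}$, the restriction of $\dot J_0$ to $(0,1)$-vectors is $2\sqrt{-1}A_i$. So each $A_i$ is invariant.
\end{proof}

We obtain a parallel, hence holomorphic, decomposition
\[
\hg=\cO_B\oplus\g,\qquad\g=E\otimes\C=\z\oplus\s,
\]
where $\g$ consists of the elements of mean zero, $\z$ is its centre and $\s=[\g,\g]$. By \eqref{eq:tr1} the decomposition does not depend on $\omega$, and the components of a rational element are rational. The Killing form $\kappa$ identifies $\s$ with its dual, so $\deg\s=0$. Write $E=E_\z\oplus E_\s$. Then $\sqrt{-1}E_\s$ is a family of compact real forms of $\s$, which depends on $\omega$.

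The subbundle $E_\z$ does not depend on $\omega$, since it is the real span of the rational elements of $\z$. By (ii) it is flat. Its local parallel sections are its local holomorphic sections. Their eigenvalues on $R_1$ are real, hence constant, so parallel transport preserves the rational elements. Consequently the space $\ft$ of global parallel sections of $E_\z$ is spanned by its subset $\ft_\Q$ of rational elements.

Define complex bilinear forms on $\g$ by
\[
P(D,D')=\int_{X_b}u_Du_{D'}\,\omega^m,\qquad Q(D,D')=-\int_{X_b}u_D\,\Delta u_{D'}\,\omega^m.
\]

\begin{lemma}\label{lem:forms}
The forms $P$ and $Q$ are independent of $\omega$, parallel, $\ad$-invariant, positive definite on $E$, and rational on pairs of commuting rational elements. There is a parallel decomposition into ideals $\s=\bigoplus_\mu\s_\mu$ such that $P=P_\mu\kappa$ and $Q=Q_\mu\kappa$ on $\s_\mu$, with positive rational constants $P_\mu,Q_\mu$.
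\end{lemma}

\begin{proof}
By \eqref{eq:tr2}, $P$ and $\frac{\hat S}{2}P+Q$ are the two leading coefficients of the polynomial $m!\tr(DD'|R_k)$. This gives independence of $\omega$, invariance and rationality, and it shows that both forms are holomorphic. They are real on $E$, so they are parallel. Positivity is clear. On each simple factor of $\s_b$, both forms are positive multiples of $\kappa$, and evaluating on a coroot shows that the multiples are rational. Take the $\s_\mu$ to be the joint eigenbundles of $\kappa^{-1}P$ and $\kappa^{-1}Q$.
\end{proof}

Thus $T=P^{-1}Q=-p\circ\Delta$ is a parallel automorphism of $\g$. It preserves $\z$ and acts on $\s_\mu$ by $Q_\mu/P_\mu$. Write $\Lambda\Theta=g^{i\bar l}\Theta_{i\bar l}$.

\begin{proposition}\label{prop:decouple}
Let $\gamma$ be the section of $E_\s$ with $\ad\gamma=\Lambda\Theta$. Then
\[
p(\theta)=2T\gamma+\theta_\z
\]
for a section $\theta_\z$ of $E_\z$.
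\end{proposition}

\begin{proof}
By Proposition \ref{prop:connection}, $\gamma$ is the $\s$-component of $p(c)$, and $c-\gamma$ is $K_b$-invariant on each fibre. By \eqref{eq:theta}, $\theta+2\Delta\gamma$ is then $K_b$-invariant. The projection $p$ is equivariant, so it sends invariant functions to the centre.
\end{proof}

\subsection{The Futaki invariant}
For $D\in H^0(B,\g)$ define
\[
\Fut(D)=-\frac{m+1}{n}\int_BP(D,p(\theta))\,\omega_B^n.
\]
Such a $D$ acts on $(X,jL+H)$, with potential $u_D$ for the metric $\omega+j\omega_B$. As $u_D$ has mean zero on each fibre, \eqref{eq:expansion} shows that its classical Futaki invariant, the integral in \eqref{eq:DFFut}, is
\begin{equation}\label{eq:Futexp}
\binom{m+n}{n-1}\Fut(D)\,j^{n-1}+O(j^{n-2}).
\end{equation}
Hence $\Fut$ is independent of $\omega$. If $D$ generates a $\C^*$-action, then $\Fut(D)$ is the invariant $W$ of the corresponding product degeneration. In particular $\Fut$ is rational on $\ft_\Q$. So there is a unique $\zeta_0\in\ft_\Q$ with
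\begin{equation}\label{eq:zeta0}
\Fut(\zeta)=-\frac{m+1}{n}(L^n)\,P(\zeta_0,\zeta)\qquad\text{for all }\zeta\in\ft.
\end{equation}
For every $\omega$, the $L^2$-projection of $\theta_\z$ to $\ft$ is $\zeta_0$.

\subsection{Existence}
For a smooth section $\sigma$ of $\g$, let $e^\sigma\cdot h$ be the image of the metric $h$ on $H$ under the automorphisms $e^{\sigma(b)}$ of the line bundles $H_b$. Its curvature is again relatively cscK. If $\sigma$ is a section of $E$, then $e^{\sigma/2}\cdot h$ has local weight $\phi+u_\sigma+O(|\sigma|^2)$.

\begin{proposition}\label{prop:prescribe}
Let $\nabla'$ be the Chern connection of a hermitian metric on $\s$, and suppose that $\nabla'$ preserves the bracket. Then there is a relatively cscK metric with $\nabla|_\s=\nabla'$ and $\theta_\z=\zeta_0$.
\end{proposition}

\begin{proof}
The holonomy group of $\nabla'$ is a relatively compact subgroup of $\Aut(\s_b)$. It acts isometrically on the space of compact real forms of $\s_b$, which is a symmetric space of noncompact type. By Cartan's fixed point theorem it fixes a point. So $\s$ has a $\nabla'$-parallel family of compact real forms.

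Start with any relatively cscK metric $h$. By the polar decomposition, this family is $e^{\ad\sigma}(\sqrt{-1}E_\s)$ for a unique smooth section $\sigma$ of $E_\s$. After replacing $h$ by $e^\sigma\cdot h$, it is $\sqrt{-1}E_\s$ itself. Now $\nabla$ and $\nabla'$ have the same $(0,1)$-part and preserve the same real structure, so they agree on $\s$.

Next let $\sigma$ be a smooth section of $E_\z$. Passing to $e^{\sigma/2}\cdot h$ does not change $E_\s$, so it does not change $\nabla|_\s$. We claim that it changes $p(\theta)$, viewed as a section of $\g$, by $2T\Delta_B\sigma$, where $\Delta_B=g^{i\bar l}\nabla_i\nabla_{\bar l}$.

Take coordinates $s$ centred at $b$ and a flat frame of $E_\z$. Write $\sigma=w+\bar w+q$, where $w$ is a holomorphic section of $\z$ and $q=\sigma_{i\bar l}(b)s^i\bar s^l+O(|s|^3)$. The automorphisms $e^{(\bar w-w)/2}$ preserve $h$, so
\[
e^{\sigma/2}\cdot h=e^w\cdot(e^{q/2}\cdot h).
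\]
Here $e^w$ is a holomorphic automorphism of $(X,H)$ over a neighbourhood of $b$ and acts trivially on $\g$. It therefore has no effect on $p(\theta)$. The metric $e^{q/2}\cdot h$ has weight $\phi+u_q+O(|s|^4)$. On $X_b$ this leaves the fibre metric and the $A_i$ unchanged, and adds the potential of $\Delta_B\sigma$ to $c$. The claim now follows from \eqref{eq:theta}.

Finally, $\Delta_B$ is elliptic and self-adjoint on $E_\z$ with kernel $\ft$, it commutes with $T$, and $\zeta_0-\theta_\z$ is orthogonal to $\ft$. So we can solve $2T\Delta_B\sigma=\zeta_0-\theta_\z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $p(\theta)=0$, then $\Fut=0$, and $\Lambda\Theta=0$ by Proposition \ref{prop:decouple}. So $\s$ is Hermite--Einstein, hence polystable.

Conversely, if $\s$ is polystable then it has a metric with $\Lambda\Theta=0$ \cite{UY86}. The bracket is a holomorphic section of $\Hom(\s\otimes\s,\s)$, so it is parallel by the Bochner formula. Propositions \ref{prop:prescribe} and \ref{prop:decouple} give a relatively cscK metric with $p(\theta)=\zeta_0$. If $\Fut$ vanishes on $\ft$, then $\zeta_0=0$.
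\end{proof}

\section{Degenerations associated to filtrations}\label{sec:filtrations}

\subsection{Lie filtrations}
\begin{definition}
A \emph{Lie filtration} of $\s$ is a decreasing, left-continuous filtration $(F^a)_{a\in\R}$ from $\s$ to $0$ by saturated subsheaves, with finitely many jumps, all rational, such that
\[
[F^a,F^{a'}]\subset F^{a+a'},\qquad(F^a)^\perp=F^{>-a}.
\]
Here $\perp$ refers to $\kappa$. Let $U_F$ be the big open set on which all the $F^a$ are subbundles. A \emph{generator} at $b\in U_F$ is an element $x\in F^0_b$ such that $\ad x$ acts on each $\gr^a\s_b$ by $a$.
\end{definition}

\begin{lemma}\label{lem:generator}
The generators form an algebraic affine bundle over $U_F$ modelled on $F^{>0}$, and each of them is rational. Given a relatively cscK metric, exactly one generator at each point lies in $E_\s$, and it depends smoothly on the point.
\end{lemma}

\begin{proof}
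The Killing form of $\gr\s_b$ is the form induced by $\kappa$, which is nondegenerate by the second axiom. So $\gr\s_b$ is semisimple, and its grading derivation is $\ad\bar x$ for a unique $\bar x\in\gr^0\s_b$. This defines an algebraic section $\bar x$ over $U_F$, and the generators are its lifts to $F^0$. For a generator $x$, the operator $\ad x$ is diagonalisable with rational eigenvalues and splits $F$. Hence $x$ is rational and $F^0_b$ is parabolic.

Some conjugate of $x$ lies in $E_\s$. By the Iwasawa decomposition, we may take the conjugating element in the parabolic subgroup, and the result is then again a generator. For a generator in $E_\s$, the eigenspaces of $\ad x$ give the orthogonal splitting of $F$ for the metric $\kappa(\cdot,\bar\cdot\,)$. This gives uniqueness and smoothness.
\end{proof}

Since $\ad x$ preserves each ideal, $F^a=\bigoplus_\mu F^a\s_\mu$ where $F^a\s_\mu=F^a\cap\s_\mu$. With degrees taken with respect to $L$, we define
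\[
\deg_QF=\sum_\mu Q_\mu\sum_aa\deg\gr^a\s_\mu=\sum_\mu Q_\mu\int_\R\deg F^a\s_\mu\,da.
\]
The two expressions agree because $\deg\s_\mu=0$.

\subsection{The associated degeneration}
A \emph{reduction} is a triple $\lambda=(\lambda_0,\zeta,F)$, where $\lambda_0\in\Q$, $\zeta\in\ft_\Q$ and $F$ is a Lie filtration. For a generator $x$ at $b$, the element $\lambda_x=\lambda_0+\zeta+x$ of $\hg_b$ is rational. By continuity, its eigenvalues on $R_1$ do not depend on $b$ or $x$. We call $\lambda$ \emph{integral} if they are integers. This can always be arranged by scaling $\lambda$.

For integral $\lambda$, let $G^aR_k$ be the sum of the eigenspaces of $\lambda_x$ with eigenvalue at least $a$. Elements of $F^{>0}$ strictly raise this filtration, so it does not depend on $x$. We obtain a multiplicative filtration of $R|_{U_F}$ by subbundles, and we set
\[
\A'=\bigoplus_{k,a}t^{-a}G^aR_k,\qquad\X(\lambda)=\Proj\A'\longrightarrow U_F\times\C.
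\]
A local algebraic generator identifies $\A'$ with $R[t]$. So $\X(\lambda)$ is product-type, and $\A'$ is generated in degree one.

\begin{proposition}\label{prop:dictionary}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every integral reduction $\lambda$, there is a normal fibration degeneration with $W_0=0$ which equals $\X(\lambda)$ over $U_F$.
\item Let $\X$ be a normal fibration degeneration with $W_0=0$, and let $\A=\bigoplus_k\Pi_*(k\H)\subset R[t,t^{-1}]$. There is an integral reduction $\lambda$ such that $\A\subset\A'$ over $U_F$, with equality over a dense open subset of $B$.
\item The degeneration $\X(\lambda)$ is a product over a big open set if and only if $F$ has a generator that extends to a holomorphic section of $\s$ over $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Extend each $G^aR_1$ to a saturated subsheaf of $R_1$ on $B$. Take the $\cO_B[t]$-subalgebra of $R[t,t^{-1}]$ generated by $\bigoplus_at^{-a}G^aR_1$, and normalise its $\Proj$. The fibres over $B\times\C$ are connected by Zariski's theorem. The general fibre over $B$ is a product, so $W_0=0$.

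(ii) We may assume that $\A$ is generated in degree one. Write $\A_1=\bigoplus_at^{-a}\tilde G^aR_1$. For general $b$ the test configuration $\X_b$ is a product. So some $D\in\hg_b$ preserves $\tilde G_b$ and acts on each $\gr^a$ by $a$. This is a system of inhomogeneous linear equations for $D$ with algebraic coefficients. It therefore has an algebraic solution $\lambda_0+\zeta+x$ over a dense Zariski open set $U_0$.

The solution is rational at each point, and so are its three components. Thus $\lambda_0$ is constant, and $\zeta$ is a holomorphic, hence parallel, section of $E_\z$. It extends to $B$ because $\pi_1(U_0)\to\pi_1(B)$ is surjective. The filtration by eigenvalues of $\ad x$ extends by saturation to a Lie filtration $F$, with generator $x$ over $U_0$. The resulting subsheaves $G^aR_1$ agree with $\tilde G^aR_1$ over $U_0$ and are saturated over $U_F$. Hence they contain $\tilde G^aR_1$ over $U_F$.

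(iii) If $x$ is a global generator, then $\lambda_x$ generates a $\C^*$-action on $(X,H)$ over $B$, and $\X(\lambda)$ is the corresponding product. Conversely, a product structure over a big open set gives a section $D$ of $\hg$ there whose eigenspaces split $G$. It extends to $B$ by Hartogs' theorem. For any generator $x$, the difference $D-\lambda_x$ strictly raises $G$. It is therefore a sum of eigenvectors of $\ad\lambda_x$ with positive eigenvalue, and lies in $F^{>0}$. So the $\s$-component of $D$ is a generator.
\end{proof}

\begin{proposition}\label{prop:value}
If $B$ is a curve and $\lambda$ is an integral reduction, then
\[
W(\X(\lambda))=\Fut(\zeta)-2(m+1)\deg_QF.
\]
\end{proposition}

\begin{proof}
Here $U_F=B$. The central fibre $X_0=\Proj\gr R$ is isomorphic to $X$ locally over $B$. Its bundle of Lie algebras is $\z\oplus\gr\s$, with the same constants $Q_\mu$. A smooth generator identifies $\gr R$ with $R$ as smooth bundles of algebras, and so transports a relatively cscK metric from $X$ to $X_0$. The grading of $\gr R$ is generated by $\lambda_0+\zeta+\bar x$. By \eqref{eq:DFFut} and \eqref{eq:Futexp},
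\[
W(\X(\lambda))=\Fut_{X_0}(\zeta)+\Fut_{X_0}(\bar x).
\]
The action of $\zeta$ preserves $G$. So for $j,k\gg0$ its trace on $H^0(X,k(jL+H))$ equals its trace on the associated graded space, which is the corresponding space of sections on $X_0$. By \eqref{eq:tr1}, $\Fut_{X_0}(\zeta)=\Fut(\zeta)$.

Proposition \ref{prop:decouple}, applied to $X_0$, gives
\[
\Fut_{X_0}(\bar x)=-2(m+1)\int_BQ(\bar x,\gamma)\,\omega_B=-2(m+1)\sum_\mu Q_\mu\int_B\tr_{\gr\s_\mu}(\ad\bar x\circ\Lambda\Theta)\,\omega_B.
\]
As $\ad\bar x$ is holomorphic, and the curvatures of two metrics differ by a $\db$-exact form, the last integral is independent of the hermitian metric on $\gr\s_\mu$. For a metric making the grading orthogonal, it equals $\sum_aa\deg\gr^a\s_\mu$.
\end{proof}

\section{A local inequality}\label{sec:local}

We now compare a general degeneration with its product-type model. In the first two results below, $(Y,H)$ is a cscK manifold of dimension $m$ and volume $V$, whose section ring $\bigoplus_kR_k$ is generated in degree one, and $N_k=\dim R_k$.

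\subsection{Chow weights}
The following is Donaldson's bound \cite{Don05}, in the form we need.

\begin{lemma}\label{lem:chow}
There is a constant $C$ with the following property for all large $k$. Take a $\Z$-filtration of $R_k$ with jumps $a_1,\ldots,a_{N_k}\in[-Mk,0]$, and let $w_r$ be the total weight of the filtration that it generates on $R_{rk}$. Then
\[
\lim_{r\to\infty}\frac{w_r}{rN_{rk}}\geq\frac{1}{N_k}\sum_ia_i-\frac{CM}{k}.
\]
\end{lemma}

\begin{proof}
Use the cscK metric to choose an $L^2(\omega^m)$-orthonormal basis $\sigma_i$ of $R_k$ adapted to the filtration, and put $\psi_\tau=\log\sum_ie^{\tau a_i}|\sigma_i|^2$. The derivative of the Monge--Amp\`ere energy along this ray,
\[
I(\tau)=\frac{1}{k^mV}\int_Y\dot\psi_\tau\,(k\omega+dd^c\psi_\tau)^m,
\]
is nondecreasing, and as $\tau\to\infty$ it tends to the limit in the statement \cite{Don05,BHJ19}. Since the scalar curvature is constant, the Bergman kernel expansion \cite{Lu00} gives $\sum_i|\sigma_i|^2=\frac{N_k}{V}(1+O(k^{-2}))$ in $C^2$. Hence
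\[
I(0)=\frac{1}{N_k}\sum_ia_i\int_Y|\sigma_i|^2\,(1+O(k^{-2}))\,\omega^m\geq\frac{1}{N_k}\sum_ia_i-\frac{CM}{k}.\qedhere
\]
\end{proof}

\subsection{Modifications over a point of a surface}
Let $(\cO,\fm)$ be the local ring of a smooth surface at a closed point, with parameters $s,t$.

\begin{proposition}\label{prop:local}
Let $\A'$ be a graded $\cO$-algebra whose graded pieces are free of finite rank, with $\A'/\fm\A'=\bigoplus_kR_k$. Let $\A\subset\A'$ be a graded $\cO$-subalgebra, and let $M$ be a positive integer such that $\fm^{Mk}\A'_k\subset\A_k$ for all $k$. Put $\ell(k)=\dim\A'_k/\A_k$. Then $e=\lim_k\ell(k)/(k^2N_k)$ exists, and
\[
\frac{\ell(k)}{k^2N_k}\geq e\Bigl(1+\frac{1}{Mk}\Bigr)-O(k^{-2}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: initial terms.} For $i,j\geq0$ let $I_{i,j}=(s^it^j,s^{i+1})$. Let $R_k^{i,j}$ be the image of $\A_k\cap I_{i,j}\A'_k$ in $I_{i,j}\A'_k/I_{i,j+1}\A'_k\cong R_k$. These subspaces increase with $i$ and $j$, they equal $R_k$ when $i+j\geq Mk$, and
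\[
R_k^{i,j}\cdot R_{k'}^{i',j'}\subset R_{k+k'}^{i+i',j+j'}.
\]
Filtering $\A'_k/\A_k$ by the ideals $I_{i,j}$ gives
\[
\ell(k)=\sum_{i=0}^{Mk}\ell(k,i),\qquad\text{where }\ell(k,i)=\sum_{j\geq0}\codim R_k^{i,j}.
\]

\emph{Step 2: a convex function.} We use Okounkov bodies as in \cite{LM09,BC11}. Let $\nu:R_k\setminus0\to\Z^m$ be the valuation of a flag in $Y$, and let $\Omega$ be the Okounkov body of $H$, of volume $|\Omega|=\lim N_k/k^m$. The sets
\[
\Gamma_k=\{(\nu(\sigma),i,j):0\neq\sigma\in R_k^{i,j}\}
\]
form a graded semigroup. The closure $\Sigma$ of $\bigcup_kk^{-1}\Gamma_k$ is a convex subset of $\Omega\times\R_{\geq0}^2$. It is stable under increasing the last two coordinates $x,y$, and contains all points with $x+y\geq M$. So $\Sigma=\{y\geq g(q,x)\}$ for a convex function $g:\Omega\times[0,\infty)\to[0,M]$ that vanishes for $x\geq M$. Put
\[
f(x)=\frac{1}{|\Omega|}\int_\Omega g(q,x)\,dq.
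\]
Then $f$ is convex and nonnegative, and $f(M)=0$.

Let $\Gamma'_k\subset\Gamma_k$ be given by $i,j\leq Mk$. A subspace of $R_k$ has as many values under $\nu$ as its dimension, so $\ell(k)=(Mk+1)^2N_k-\#\Gamma'_k$. The semigroup $\Gamma'$ is linearly bounded. It generates $\Z^{m+3}$ as a group, since it contains $(\nu(\sigma),i,Mk)$ and $(\nu(\sigma),Mk,j)$ in degree $k$ for all nonzero $\sigma\in R_k$ and all $0\leq i,j\leq Mk$. By \cite[Proposition 2.1 and Lemma 2.2]{LM09}, $\#\Gamma'_k/k^{m+2}$ tends to the volume of $\Sigma\cap\{x,y\leq M\}$. Thus $e$ exists, and
\[
e=\int_0^Mf(x)\,dx.
\]

\emph{Step 3: slices.} Fix $k\gg0$ and $0\leq i\leq Mk$, and put $x=i/k$. The points of $\Gamma'_{rk}$ with middle coordinate $ri$ are lattice points in the dilate by $rk$ of the convex set $\{(q,y):g(q,x)\leq y\leq M\}$. This set has volume $|\Omega|(M-f(x))$. Counting lattice points gives
\begin{equation}\label{eq:slice}
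\liminf_{r\to\infty}\frac{\ell(rk,ri)}{rkN_{rk}}\geq f(x).
\end{equation}
Now filter $R_k$ by $G^{-j}=R_k^{i,j}$ for $j\geq0$, with $G^1=0$. The jumps lie in $[-Mk,0]$ and have sum $-\ell(k,i)$. In the filtration generated on $R_{rk}$, the step of index $-j$ is contained in $R_{rk}^{ri,j}$, so $w_r\leq-\ell(rk,ri)$. Lemma \ref{lem:chow} and \eqref{eq:slice} give
\[
\frac{\ell(k,i)}{kN_k}\geq f(i/k)-\frac{CM}{k^2},
\]
with $C$ independent of $i$ and $k$.

\emph{Step 4: summation.} The trapezium rule overestimates the integral of a convex function. Applied with step $1/k$ and with step $M$, it gives
\[
\sum_{i=0}^{Mk}f(i/k)\geq ke+\frac{f(0)}{2},\qquad\frac{Mf(0)}{2}\geq e.
\]
Summing the estimate of Step 3 over $i$, we obtain $\ell(k)/(kN_k)\geq ke+e/M-O(k^{-1})$.
\end{proof}

\subsection{The invariant of a general degeneration}
\begin{proof}[Proof of Theorem \ref{thm:formula}]
Take $\lambda$ and $\A\subset\A'$ from Proposition \ref{prop:dictionary}(ii), with $\A$ generated in degree one. Write $(\X',\H')$ for $\X(\lambda)$. Let $Z\subset U_F$ be the image of the common zero locus of $\A_1$ on $\X'$; it is a proper closed subset. Over $U_F\setminus Z$, the inclusion $\A\subset\A'$ defines a birational morphism $\X'\to\X$ pulling $\H$ back to $\H'$. It is finite because $\H'$ is relatively ample, so it is an isomorphism because $\X$ is normal. Conversely, over an open set where $\X$ is product-type the subsheaves $\tilde G^aR_1$ are subbundles, so $\A=\A'$ and the set misses $Z$. It therefore suffices to prove that
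\begin{equation}\label{eq:main}
W(\X)\geq\Fut(\zeta)-2(m+1)\deg_QF,
\end{equation}
with equality exactly when $Z$ has codimension at least two.

Let $C$ be a general complete intersection curve as in \eqref{eq:restrict}. Then $C\subset U_F$, and $C$ meets $Z$ if and only if $Z$ has codimension one. Restriction to $C$ multiplies each term of \eqref{eq:main} by $N^{n-1}$. For $\Fut(\zeta)$, this is \eqref{eq:restrict} applied to a product degeneration. By Proposition \ref{prop:value}, we need only compare $W(\X|_C)$ with $W(\X'|_C)$. They are equal if $C$ misses $Z$, so suppose that $C$ meets $Z$.

We now drop $C$ from the notation. Thus $\X=\Proj\A$, where $\A\subset\A'$ is generated by the image of the original $\A_1$, and $\A'_1/\A_1$ is supported at finitely many points of $C\times\{0\}$. Let $\ell(k)$ be the length of $\A'_k/\A_k$. For $k\gg0$, relative Serre vanishing gives
\[
\ell(k)=\chi(\overline\X',k\overline\H')-\chi(\overline\X,k\overline\H)=e_0k^{m+2}+e_1k^{m+1}+O(k^m).
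\]
The two-term Riemann--Roch formula on normal varieties \cite[Theorem A.1]{BHJ17} gives
\begin{align*}
(m+2)!\,e_0&=(\overline\H')^{m+2}-\overline\H^{\,m+2},\\
2(m+1)!\,e_1&=K_{\overline\X}\cdot\overline\H^{\,m+1}-K_{\overline\X'}\cdot(\overline\H')^{m+1}.
\end{align*}
The two degenerations agree away from finitely many points of $C\times\P^1$. So we may replace both canonical classes here by the relative ones, and the second line of \eqref{eq:W} is the same for both. Hence
\[
W(\X)-W(\X')=(m+1)!\,(2e_1-\hat Se_0).
\]

Choose $M$ such that $\fm^M\A'_1\subset\A_1$ at each of the finitely many points. As $\A'$ is generated in degree one, $\fm^{Mk}\A'_k\subset\A_k$. The fibre of $\X'$ at each point is a fibre of $X$, and so is cscK. Apply Proposition \ref{prop:local} at each point and add the results. Since $N_k=\frac{V}{m!}k^m\bigl(1+\frac{\hat S}{2k}+O(k^{-2})\bigr)$, we find
\[
2e_1-\hat Se_0\geq\frac{2e_0}{M}.
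\]

It remains to see that $e_0>0$. Because $C$ meets $Z$, there is a point of the smooth variety $\X'$ at which all of $\A_1$ vanishes. Then $\A_k$ vanishes there to order at least $k$. But $\H'$ is relatively very ample, so $\A'_k$ generates all $(k-1)$-jets at that point. Therefore $\ell(k)\geq\binom{k+m+1}{m+2}$, and $e_0>0$.
\end{proof}

\section{Polystability}\label{sec:polystability}

\subsection{Optimal symplectic connections imply polystability}
\begin{lemma}\label{lem:CW}
Let $\omega$ be a relatively cscK metric, $\lambda$ a reduction, and $x$ the generator of $F$ lying in $E_\s$. Then
\[
\Fut(\zeta)-2(m+1)\deg_QF\geq-\frac{m+1}{n}\int_{U_F}P(\zeta+x,p(\theta))\,\omega_B^n.
\]
If equality holds, then $x$ extends to a holomorphic section of $\s$.
\end{lemma}

\begin{proof}
Let $\pr^a$ be the orthogonal projection of $\s_\mu$ onto $F^a\s_\mu$. The Chern--Weil formula for saturated subsheaves \cite[Lemma 3.2]{Sim88} reads
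\[
n\deg F^a\s_\mu=\int_{U_F}\bigl(\tr(\pr^a\Lambda\Theta)-|\db\pr^a|^2\bigr)\,\omega_B^n.
\]
For large $a_0$ we have $\ad x=\int_{-a_0}^\infty\pr^a\,da-a_0$ on $\s_\mu$, and $\Lambda\Theta=\ad\gamma$ is traceless there. Integrating over $a$ and using Proposition \ref{prop:decouple},
\[
n\deg_QF\leq\int_{U_F}Q(x,\gamma)\,\omega_B^n=\frac12\int_{U_F}P(x,p(\theta))\,\omega_B^n.
\]
Together with the definition of $\Fut(\zeta)$, this is the stated inequality. In the case of equality, all the $\pr^a$ are holomorphic. Then so is $x$, and it extends by Hartogs' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, necessity of polystability]
Suppose that $p(\theta)=0$, and let $\X$ be a normal degeneration with $W_0=0$. Theorem \ref{thm:formula} and Lemma \ref{lem:CW} give $W_1\geq0$. If $W_1=0$, then equality holds in both. So $\X=\X(\lambda)$ over a big open set, and $F$ has a global holomorphic generator. By Proposition \ref{prop:dictionary}(iii), $\X$ is a product over a big open set.
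\end{proof}

\subsection{Polystability implies existence}
We must produce Lie filtrations when $\s$ is not polystable. We use the facts that, modulo torsion and subsets of codimension two, a tensor product of semistable sheaves is semistable \cite[Theorem 3.1.4]{HL10}, and a tensor product of polystable sheaves is polystable \cite{BS94}.

\begin{lemma}\label{lem:HN}
The Harder--Narasimhan filtration of $\s$, indexed by slope, is a Lie filtration. If $x=\sum_\mu x_\mu$ is a generator, with $x_\mu\in\s_\mu$, then
\[
\sum_aa\deg\gr^a\s_\mu=\kappa(x_\mu,x_\mu).
\]
In particular, its degree $\deg_Q$ is positive unless $\s$ is semistable.
\end{lemma}

\begin{proof}
This is the argument of \cite{AB83}. The Harder--Narasimhan slopes of $F^a\otimes F^{a'}$ are at least $a+a'$, while those of $\s/F^{a+a'}$ are smaller. So the bracket induces the zero map between them. The second axiom follows from $\s\cong\s^*$. The filtration restricts to the Harder--Narasimhan filtration of each summand $\s_\mu$, so both sides of the formula equal $\sum_aa^2\operatorname{rk}\gr^a\s_\mu$.
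\end{proof}

\begin{lemma}\label{lem:socle}
If $\s$ is semistable but not polystable, there is a Lie filtration $F$ with $\deg_QF=0$ that has no global holomorphic generator.
\end{lemma}

\begin{proof}
The semistable sheaves of degree zero, taken modulo codimension two, form an abelian category of finite length \cite[Section 1.6]{HL10}. It is closed under duals and tensor products. The subobjects of $\s$ are its saturated subsheaves of degree zero. They are determined by their fibres at the generic point of $B$, where all the linear algebra below takes place. Write $\soc$ for the sum of the simple subobjects of an object. Morphisms preserve socles, and a tensor product of socles lies in the socle of the tensor product.

It follows that $\fa=\soc\s$ is a subalgebra of $\s$, and that $\soc(\End\s)$ is closed under composition. As $\s$ is locally free and not polystable, $\fa\neq\s$. The nonzero subobject $\fa^\perp$ contains a simple subobject, so $\fn_0=\fa\cap\fa^\perp$ is a nonzero ideal of $\fa$.

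We claim that $\fn_0$ consists of nilpotent elements. Let $\varpi:\End\s\to\s$ be the morphism defined by $\kappa(\varpi(M),y)=\tr(M\circ\ad y)$. For $y\in\fn_0$ and $r\geq1$, the endomorphism $(\ad y)^r$ lies in $\soc(\End\s)$. So $\varpi((\ad y)^r)\in\fa$, and since $y\in\fa^\perp$,
\[
\tr(\ad y)^{r+1}=\kappa\bigl(\varpi((\ad y)^r),y\bigr)=0.
\]
This proves the claim.

We now follow the construction of Borel and Tits \cite{BT71}. Let $\fp_i$ be the normaliser of $\fn_i$, and put $\fn_{i+1}=\fp_i\cap\fp_i^\perp$. These are subobjects, since $\fp_i$ is the kernel of $\s\to\Hom(\fn_i,\s/\fn_i)$. Each $\fp_i$ is an algebraic subalgebra. Hence $\fn_{i+1}$ is the Lie algebra of its unipotent radical, which is its largest ideal of nilpotent elements. So $\fn_i\subset\fn_{i+1}$ and $\fp_i\subset\fp_{i+1}$, and the sequences stabilise at $\fn\neq0$ and $\fp\supset\fa$. Now $\fp$ is the normaliser of $\fn$, and $\fn$ is the set of nilpotent elements of the radical of $\fp$. By Morozov's theorem \cite[Ch.~VIII, \S10, Theorem 2]{Bou}, $\fp$ is parabolic with nilradical $\fn$.

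Define a filtration with integer jumps by $F^1=\fn$, by $F^{a+1}=[\fn,F^a]$ for $a\geq1$, and by $F^{-a}=(F^{a+1})^\perp$ for $a\geq0$, saturating at each step. This is the filtration of the standard grading attached to $\fp=F^0$, so it is a Lie filtration. All its steps are subobjects, and so are their summands $F^a\s_\mu$. Thus $\deg_QF=0$.

Suppose that $x$ were a global holomorphic generator. The negative eigenspaces of $\ad x$ would give a nonzero direct summand of $\s$ complementary to $\fp$. This summand would contain a simple subobject, contradicting $\soc\s\subset\fp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, sufficiency of polystability]
Suppose that the fibration is polystable. By Proposition \ref{prop:dictionary}(i) and Theorem \ref{thm:formula}, each reduction gives, after scaling, a normal degeneration with $W_0=0$ and
\[
W=\Fut(\zeta)-2(m+1)\deg_QF.
\]
Taking $F$ trivial and $\pm\zeta\in\ft_\Q$ shows that $\Fut$ vanishes on $\ft$. Taking $\zeta=0$ and the filtration of Lemma \ref{lem:HN} shows that $\s$ is semistable. If $\s$ were not polystable, Lemma \ref{lem:socle} would give a normal degeneration with $W_0=W_1=0$. By Proposition \ref{prop:dictionary}(iii) it would not be a product over any big open set, a contradiction. So $\s$ is polystable, and Theorem \ref{thm:criterion} provides an optimal symplectic connection.
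\end{proof}

When $B$ is a curve, every degeneration used in this proof is product-type. This gives the following.

\begin{corollary}
A fibration over a curve is polystable if and only if it is polystable with respect to product-type fibration degenerations.
\end{corollary}

\section{An Atiyah--Bott formula}\label{sec:AB}

The norms in Theorem \ref{thm:AB} are defined as follows. On the analytic side,
\[
\|p(\theta)\|_{L^2}^2=\int_Xp(\theta)^2\,\omega^m\wedge\omega_B^n=\int_BP(p(\theta),p(\theta))\,\omega_B^n.
\]
On the algebraic side, we use Donaldson's $L^2$-norm of the general fibre $\X_b$. If $a_1,\ldots,a_{N_k}$ are its weights in degree $k$ and $\bar a$ is their mean, then
\[
\|\X\|^2=(L^n)\lim_{k\to\infty}\frac{m!}{k^{m+2}}\sum_i(a_i-\bar a)^2.
\]
By \eqref{eq:tr2}, this equals $(L^n)P(\zeta+x,\zeta+x)$ for any generator $x$ of the reduction associated to $\X$.

We need one fact about Donaldson's heat flow $h_t^{-1}\dot h_t=-\Lambda\Theta_t$ on $\s$, which exists for all time \cite{Don85}.

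\begin{lemma}\label{lem:flow}
If the Chern connection of $h_0$ preserves the bracket, then so does that of $h_t$ for all $t\geq0$.
\end{lemma}

\begin{proof}
Regard the bracket as a holomorphic section $\beta$ of $\Hom(\s\otimes\s,\s)$. The induced metrics on this bundle also follow the heat flow. Put $\psi=\nabla_t^{1,0}\beta$ and $\partial^*\psi=-g^{i\bar l}\nabla_{\bar l}\psi_i$, so that $\Lambda\Theta\,\beta=\partial^*\psi$. The time derivative of $\nabla^{1,0}_t$ is $-\nabla^{1,0}(\Lambda\Theta)$, so
\[
\dot\psi=-\nabla^{1,0}\partial^*\psi+\Lambda\Theta\,\psi.
\]
It follows that $\frac{d}{dt}\|\psi\|_{L^2}^2\leq\sup|\Lambda\Theta_t|\,\|\psi\|_{L^2}^2$. As $\psi=0$ initially, it remains zero by Gr\"onwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AB}]
Recall that $\binom{m+n}{n}=\frac{m+1}{n}\binom{m+n}{n-1}$. Theorem \ref{thm:formula}, Lemma \ref{lem:CW} and the Cauchy--Schwarz inequality give
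\begin{equation}\label{eq:lower}
W_1(\X)\geq-\binom{m+n}{n}\|\X\|\,\|p(\theta_\omega)\|_{L^2}
\end{equation}
for every $\omega$ and every normal $\X$ with $W_0=0$.

Let $x=\sum_\mu x_\mu$ be a generator of the Harder--Narasimhan filtration, and put $\kappa_\mu=\kappa(x_\mu,x_\mu)$. Let $F_*$ be the Lie filtration obtained by rescaling it on each $\s_\mu$, with generator $x_*=\frac{2n}{(L^n)}Tx$. Its jumps are rational by Lemma \ref{lem:forms}. Define $\delta\geq0$ by
\[
\delta^2=(L^n)P(\zeta_0+x_*,\zeta_0+x_*)=(L^n)P(\zeta_0,\zeta_0)+\frac{4n^2}{(L^n)}\sum_\mu\frac{Q_\mu^2}{P_\mu}\kappa_\mu.
\]
Lemma \ref{lem:HN} gives $\deg_QF_*=\frac{(L^n)}{2n}P(x_*,x_*)$. With \eqref{eq:zeta0}, this yields
\[
\Fut(\zeta_0)-2(m+1)\deg_QF_*=-\frac{m+1}{n}\delta^2.
\]
So if $\delta>0$, an integral multiple of $(0,\zeta_0,F_*)$ gives a normal degeneration $\X_*$ with $W_0=0$ and
\begin{equation}\label{eq:optimal}
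W_1(\X_*)=-\binom{m+n}{n}\|\X_*\|\,\delta.
\end{equation}

Now run the heat flow on $\s$, starting from the $L^2$-metric of a relatively cscK metric. It preserves the orthogonal decomposition $\bigoplus_\mu\s_\mu$. Jacob \cite[Theorem 1]{Jac} (see also \cite{Sib}) proves that along the flow on any holomorphic bundle, $\Lambda\Theta_t-\Psi_t\to0$ in $L^2$. Here $\Psi_t$ is a self-adjoint endomorphism whose eigenvalues are the Harder--Narasimhan slopes, multiplied in our normalisation by $n/(L^n)$. Therefore
\[
\int_B\tr_{\s_\mu}\bigl((\Lambda\Theta_t)^2\bigr)\,\omega_B^n\longrightarrow\frac{n^2}{(L^n)}\kappa_\mu.
\]
By Lemma \ref{lem:flow} and Proposition \ref{prop:prescribe}, for each $t$ there is a relatively cscK metric $\omega_t$ that induces the Chern connection of $h_t$ on $\s$ and has $\theta_\z=\zeta_0$. By Proposition \ref{prop:decouple},
\[
\|p(\theta_{\omega_t})\|_{L^2}^2=(L^n)P(\zeta_0,\zeta_0)+4\sum_\mu\frac{Q_\mu^2}{P_\mu}\int_B\tr_{\s_\mu}\bigl((\Lambda\Theta_t)^2\bigr)\,\omega_B^n\longrightarrow\delta^2.
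\]

If $\delta=0$, the infimum is zero, and \eqref{eq:lower} shows that the fibration is semistable. If $\delta>0$, then \eqref{eq:lower} and \eqref{eq:optimal} show that both sides of the formula equal $\delta$, that $\X_*$ attains the supremum, and that the fibration is not semistable.
\end{proof}

\end{document}
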